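# Finiteness for dual reflexive Gorenstein cones and Calabi–Yau complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batyrev and Borisov showed that dual nef-partitions give dual reflexive Gorenstein cones. For fixed Calabi–Yau dimension $n$ there are infinitely many such cones, of unbounded dimension. We prove that the resulting Calabi–Yau $n$-folds are birationally bounded, and that codimension $6n$ always suffices. We also prove that arbitrary reflexive Gorenstein cones of Calabi–Yau dimension $n$ have only finitely many stringy $E$-polynomials up to powers of $2$. This answers a question of Batyrev and Nill.

## 1. Introduction

Let $M,N$ be dual lattices of rank $D$. A full-dimensional pointed rational cone $\sigma\subset M_{\mathbb R}$ is *reflexive Gorenstein* if there are $\ell\in N$ and $m\in M$ taking the value $1$ on the primitive generators of $\sigma$ and $\sigma^\vee$, respectively. Its *index* is $r=\langle m,\ell\rangle$, and its *Calabi–Yau dimension* is $n=D-2r$. Its stringy $E$-function [BB2, BM, BN] is
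$$E_{st}(\sigma)=(uv)^{-r}\sum_{C\le\sigma}(-u)^{\dim C}\,\tilde S(C;v/u)\,\tilde S(C^*;uv),$$
where
$$\tilde S(C;z)=\sum_{C'\le C}(-1)^{\dim C-\dim C'}h^*(C';z)\,G([C',C];z).$$
Here $C^*$ is the dual face, $h^*$ is the numerator of the Ehrhart series, and $G$ is Stanley's toric $g$-polynomial. One has $E_{st}(\sigma^\vee;u,v)=(-u)^nE_{st}(\sigma;u^{-1},v)$.

### Known results

The main theorem of [BB], Theorem 4.6, says that dual nef-partitions of length $r$ in dimension $n+r$ give dual reflexive Gorenstein cones of dimension $n+2r$. It has since been complemented as follows.

* A cone arises in this way if and only if it and its dual are completely split [BN, Cor. 3.7]. The different mirrors attached to one such cone are birational [Li, Cl] and derived equivalent [FK].
* For every reflexive Gorenstein cone, $E_{st}$ is a polynomial whose stringy Hodge numbers are nonnegative integers [NS]. Knupfer and Nill [KN] recently described the cones with $n<0$ and proved that $E_{st}$ is zero or has degree $2n$.
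* Batyrev and Nill asked whether, for fixed $n$, only finitely many $E_{st}$ occur up to scalar multiples [BN, Question 4.21]. Lorenz and Nill [LN] proved this for cones over smooth polytopes, together with finiteness of the associated families.
* Finiteness of Calabi–Yau complete intersection threefolds in products of projective spaces goes back to [GH]. For fake weighted projective spaces, see [Gh].
* The survey [JM] reports that the Hodge numbers produced by the Batyrev–Borisov construction are bounded in each dimension, independently of the codimension. It cites its reference 64, which I have not seen. I treat this statement as known and claim no novelty for it.

### New results

The first theorem answers the Batyrev–Nill question in full. It includes the cones that come from no complete intersection, for which the theory of [BB] was introduced.

**Theorem A.** *For each $n$ there is a finite list of reflexive Gorenstein cones $\sigma_j$ of Calabi–Yau dimension $n$ with the following property. For every reflexive Gorenstein cone $\sigma$ of Calabi–Yau dimension $n$, split or not, there are $j$ and $k\in\mathbb Z$ such that*
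$$E_{st}(\sigma)=2^kE_{st}(\sigma_j),\qquad E_{st}(\sigma^\vee)=2^kE_{st}(\sigma_j^\vee).$$
*If $n=0$, then $E_{st}(\sigma)$ is zero or a power of $2$.*

The factor $2^k$ is unavoidable: taking the product with the cone over $[0,2]$ preserves $n$ and doubles $E_{st}$.

The second theorem bounds the varieties themselves up to birational equivalence. It needs no Fano, Gorenstein or nef hypothesis.

**Theorem B.** *Let $V$ be a complete complex toric variety of dimension $n+r$ with torus $T$. Let $D_1,\dots,D_r$ be effective Weil divisors with $K_V+\sum D_i\sim0$. Assume that $(V,\sum D_i)$ is log canonical and that all its log canonical centres meet $T$. Let $X$ be a component of $T\cap\bigcap D_i$ at whose generic point the $D_i$ are smooth and transversal.*

*Then $X$ is birational to a component of a complete intersection of at most $6n$ hypersurfaces in a torus, whose Newton polytopes sum to a polytope with exactly one interior lattice point. For fixed $n$, all such $X$ are birational to fibres of finitely many smooth projective families.*

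Call irreducible varieties *equivalent* if they are connected by birational maps and smooth projective deformations. The *type* of a variety is the set of equivalence classes of its components. We obtain a finite form of the Batyrev–Borisov theorem.

**Corollary C.** *For each $n$, finitely many pairs of dual nef-partitions, and hence finitely many pairs of dual cones, realize the pairs of types of all Batyrev–Borisov mirror pairs of $n$-folds. Smooth projective models of their components have only finitely many fundamental groups.*

The proofs borrow several ideas. Eliminating linear and bilinear equations follows [GH]. Eliminating quadratic terms of a potential is the physicists' "integrating out massive fields". The Gale-dual description of positive bases is due to Shephard. Computing Hodge numbers by non-archimedean integrals goes back to Batyrev and Kontsevich, and our coefficient ring is modelled on [CL].

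## 2. A counting lemma

We identify a monomial with its exponent vector $a=(a_x)$. Suppose numbers $\lambda_a\ge0$ are attached to monomials. The *mass* of a set of monomials is $\sum\lambda_a$, and its *load* on a variable $x$ is $\sum\lambda_aa_x$.

Let $Z$ be a finite set of variables whose weights $w_x$ lie in an open half-space of a real vector space. Let $\Gamma$ be the cone they generate, and put $\rho=\dim\Gamma$.

* $Z$ is *doubled* if every extremal ray of $\Gamma$ carries at least two variables.
* A *doublet* is the set of variables on an extremal ray carrying exactly two.
* A quadratic monomial $xx'$, possibly a square, is *good* if $x$ and $x'$ lie in doublets and every monomial of weight $w_x+w_{x'}$ involves only these one or two doublets.

**Lemma 1.** *Let $Z$ be doubled. Then $s:=|Z|-2\rho\ge0$. If a set of quadratic monomials has load at most $1$ on each variable, then its non-good members have mass at most $3s$.*

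*Proof.* Suppose there are $\rho+h$ extremal rays, that the $k$-th carries $n_k\ge2$ variables, and that $z$ variables lie on no extremal ray. Then
$$s=\sum(n_k-2)+z+2h\ge0.$$
Monomials involving a variable outside all doublets have mass at most
$$z+\sum_{n_k\ge3}n_k\le z+3\sum(n_k-2).$$
Quadratic monomials in a single doublet are good. Every remaining monomial determines an *edge* $E=\{k,l\}$ joining two doublets. Let $\omega_E$ be the mass of the non-good monomials with edge $E$. Then $\sum_{E\ni k}\omega_E\le2$ for each $k$.

If $E$ spans a face of $\Gamma$ and $\omega_E>0$, the relative interior of that face contains some $w_x$. These edges therefore contribute at most $2z$.

Now suppose $E=\{k,l\}$ does not span a face. Choose generators $\epsilon_j$ of the extremal rays on a common affine hyperplane not containing $0$. The vector $\epsilon_k+\epsilon_l$ is a nonnegative combination involving some other $\epsilon_j$. This gives a nonzero relation $\sum_j R^E_j\epsilon_j=0$ with $\sum_j R^E_j=0$ and $R^E_j\le0$ for $j\notin E$. By extremality, both $R^E_k$ and $R^E_l$ are positive. Normalize their sum to $1$, so that $\sum_j|R_j^E|=2$.

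Consider the matrix, indexed by these edges,
$$K_{EE'}=\omega_{E'}\sum_{j\in E'}R^E_j.$$
Its rank is at most $h$, the dimension of the space of relations. Its absolute row sums are at most $4$, so its eigenvalues have modulus at most $4$. Hence $\sum\omega_E=\operatorname{tr}K\le4h$.

The total is at most $3z+3\sum(n_k-2)+4h\le3s$. ∎

## 3. Proof of Theorem B

The case $n=0$ is trivial, so let $n\ge1$. In this section $M,N$ are the character and cocharacter lattices of $T$, and $\omega_T$ is its invariant volume form. For $b\in N$, let $\operatorname{ord}_bf$ be the minimum of $b$ on the Newton polytope of $f$.

Let $f_1,\dots,f_r$ be Laurent polynomials, and put $f=\prod f_i$ and $\eta=\omega_T/f$. Call $(T,f_1,\dots,f_r,X)$ *admissible* if:

* **(B1)** $X\subset T$ is closed and irreducible of codimension $r$, and the $f_i$ generate the maximal ideal of $\mathcal O_{T,X}$.
* **(B2)** If $\eta$ has a pole along a prime divisor on a smooth birational model of $T$, then the pole is simple and the divisor has a centre on $T$.
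* **(B3)** The vectors $b\in N$ with $\operatorname{ord}_bf\ge-1$ positively span $N_{\mathbb R}$.

The hypotheses of Theorem B give an admissible system. Choose equations $f_i$ of $D_i\cap T$, normalized by a monomial so that $\operatorname{div}_V\eta=-\sum D_i$. The orders of $\eta$ are the discrepancies of the pair, which gives (B2). The rays of the fan give (B3).

For primitive $b$, the order of $\eta$ along the corresponding toric divisor is $-1-\operatorname{ord}_bf$. Thus (B2) gives $\operatorname{ord}_bf\le-1$. It follows that $0$ is interior to the Newton polytope $\Delta$ of $f$, and that the nonzero vectors in (B3) are primitive with $\operatorname{ord}_bf=-1$. An interior lattice point of $\Delta$ pairs nonnegatively with all of them, so it is $0$.

We show that if $r>6n$, there is an admissible system with $r-1$ equations and birationally the same $X$.

### Step 1. Finding a simple equation

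Choose a minimal positively spanning set $(b_x)_{x\in Z}$ of vectors as in (B3). It embeds $M$ in $\mathbb Z^Z$. Grade the polynomial ring in the variables $Z$ by $\Lambda=\mathbb Z^Z/M$. The polynomials
$$F_i=f_i\prod_x x^{-\operatorname{ord}_{b_x}f_i}$$
are homogeneous, nonconstant and divisible by no variable. They satisfy
$$\eta=\omega_T\prod x\Big/\prod F_i.$$

Let $w_x\in\Lambda_{\mathbb R}$ be the weight of $x$. Linear forms on $\Lambda_{\mathbb R}$ are relations among the $b_x$. There is a strictly positive relation, so the weights lie in an open half-space. If an extremal ray carried only $x$, some relation would vanish at $x$ and be positive elsewhere. Then $b_x$ could be omitted. So $Z$ is doubled, with $\rho=|Z|-n-r$.

Since $0\in\Delta$, we can give masses to the monomials of the $F_i$ so that each $F_i$ has mass $1$ and the total load on each variable is $1$.

Suppose no $F_i$ contains a linear monomial or a good quadratic monomial. Then $e=|Z|-2r$ bounds the mass of the monomials of degree at least $3$, and $e+s=2n$. Lemma 1 gives $r\le e+3s\le6n$, a contradiction. So we may assume that $F_1$ contains a linear or good quadratic monomial.

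### Step 2. Taking residues

Let $H$ be the component of $\{f_1=0\}\subset T$ containing $X$. Suppose that $H$ is isomorphic to an open subset of a torus $T'$, and that
$$\operatorname{Res}_H\eta=\text{const}\cdot\omega_{T'}/(f_2'\cdots f_r'),$$
where the Laurent polynomials $f_i'$ agree with $f_i|_H$ up to units on $H$. Then the new system, with the closure of $X$, satisfies (B1).

It also satisfies (B2). Take a smooth projective model, dominating a toric compactification of $T$, on which $\operatorname{div}\eta$ has simple normal crossing support. Blowing up a stratum of the polar divisor produces a pole. So every such stratum has its centre on $T$.

On the strict transform of $H$, the divisor of the residue has simple normal crossings and integer coefficients $\ge-1$. Hence any pole of the residue, on any model, is simple and is centred at one of these strata. It therefore has a centre on $H\subset T'$.

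It remains to construct $T'$ and check (B3).

### Step 3. The linear case

After scaling, $F_1=x-P$, where $P\neq0$ does not involve $x$. Let $T'=T/b_x(\mathbb C^*)$, and choose a character $z$ of degree $1$ under $b_x$. Then $P/x=P_0/z$ for a function $P_0$ on $T'$. So $H$ is the graph $z=P_0$ over $\{P_0\ne0\}$.

The residue of $\omega_T/(1-P/x)$ is $\pm\omega_{T'}$. Thus
$$\operatorname{Res}_H\eta=\pm\,\omega_{T'}\prod_{y\ne x}y\Big/\prod_{i\ge2}F_i|_{x=P}.$$
Dehomogenizing gives the $f_i'$. The images of the $b_y$, for $y\ne x$, verify (B3).

### Step 4. The quadratic case

Now suppose $F_1$ has a good quadratic monomial and no linear one.

A homogeneous substitution $x\mapsto x+P$, with $P$ free of $x$, preserves $\omega_T\prod_{y\in Z} y$. Indeed, in the notation of Step 3 we have $x\omega_T=\pm(x/z)\,dz\wedge\omega_{T'}$, and the substitution fixes $x/z$ and translates $z$ by a function on $T'$.

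*One doublet $\{x,y\}$.* The polynomial $F_1$ contains pure powers $x^i,y^j$ with $i,j\ge2$. Its loads $l_x,l_y\le1$ satisfy $l_x/i+l_y/j=1$, so $i=j=2$. Completing the square gives $F_1=x^2-cy^2$. Here $c\ne0$ by (B1).

*Two doublets $\{x,y\}$ and $\{x',y'\}$, with $xx'$ occurring in $F_1$.* By homogeneity, up to a scalar,
$$F_1=(x+c_1y^i)(x'+c_2y'^j)-c\,y^iy'^j.$$
If $c=0$, one factor is a unit at $X$ by (B1). Transfer that factor to $F_2$ and use Step 3. Otherwise, a change of coordinates gives $F_1=xx'-cy^iy'^j$.

In both remaining cases $F_1=\mathbf x^\alpha-c\,\mathbf x^\beta$ is a binomial in the new coordinates, and these coordinates do not vanish on $H$. Hence $H$ is open in a translate $T'$ of a subtorus of the new coordinate torus. Its cocharacter lattice is $N'=N\cap(\alpha-\beta)^\perp$. The residue is a constant times $\omega_{T'}/f'$, where
$$f'=(\mathbf x^{\beta-\mathbf 1}F_2\cdots F_r)|_{T'}.$$
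Dehomogenizing the $F_i$ again gives the factors $f_i'$.

The cone $\{k\in\mathbb R^Z_{\ge0}:(\alpha-\beta)\cdot k=0\}$ maps onto $N'_{\mathbb R}$ under $k\mapsto\sum k_xb_x$. Its generators give the vectors $b_z$ for the variables $z$ not in $F_1$, together with:

* $b_x+b_y$ in the first case;
* $ib_x+b_y,\ ib_{x'}+b_y,\ jb_x+b_{y'},\ jb_{x'}+b_{y'}$ in the second.

For each of these, $\operatorname{ord}f'\ge(\beta-\mathbf 1)\cdot k\ge-1$. This proves (B3).

### Step 5. Boundedness

We may now assume $r\le6n$, so $\dim T\le7n$. We use the following theorem of Lagarias and Ziegler [LZ, Theorems 1 and 2].

> **(LZ)** For fixed $d,l\ge1$, there are finitely many unimodular equivalence classes of lattice $d$-polytopes having exactly one point of $l\mathbb Z^d$ in their interior.

So there are finitely many possibilities for $\Delta$. After multiplication by a monomial, each $f_i$ is supported in $\Delta$. Hence $X$ is a component of a fibre of one of finitely many families of finite type. Generically finite base change, resolution of generic fibres and Noetherian induction give the required smooth projective families. ∎

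*Proof of Corollary C.* For a nef-partition, $V$ is Gorenstein toric, hence has canonical singularities, and the $D_i$ are general members of base-point-free systems. By Bertini's theorem, their pullbacks to a toric resolution form a simple normal crossing divisor together with the boundary. So Theorem B applies to every component of the complete intersection, and likewise to the mirror.

Thus finitely many pairs of types occur, and we choose one pair of nef-partitions for each. The fundamental group of a smooth projective variety is invariant under equivalence. ∎

## 4. The stringy $E$-function as an integral

A general cone has no associated Calabi–Yau $n$-fold. We replace that variety by an oscillatory integral, and condition (B2) by convergence of the integral.

### The coefficient ring

Consider complex-valued functions of a ring homomorphism $\mathfrak o\to\mathbb F_q$ and a nontrivial additive character $\psi$ of $\mathbb F_q$. Here $\mathfrak o\subset\overline{\mathbb Q}$ is a finitely generated ring. Identify two functions if they agree after enlarging $\mathfrak o$. We may thus assume that $q$ is odd and that any given nonzero constant is a nonzero square in $\mathbb F_q$.

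For a variety $Y$ over $\overline{\mathbb Q}$ with a regular function $h$, put
$$[Y,h]=\sum_{y\in Y(\mathbb F_q)}\psi(h(y)),\qquad [Y]=[Y,0].$$
Let $R$ be the ring spanned over $\mathbb Q$ by the functions $q^{-j}[Y,h]$. Let $R_{\le k}$ be the span of those with $\dim Y-j\le k$, and let $\hat R$ be the completion as $k\to-\infty$.

The element $q-1$ is a unit of $\hat R$. The Gauss sum $g=[\mathbb A^1,x^2]$ satisfies $g^2=q$.

Write $E(Y)$ for the Hodge–Deligne polynomial. It has degree $2\dim Y$. We use Katz's theorem [Ka, Theorem 6.1.2]: if an integer combination of varieties has point count zero for every $\mathfrak o\to\mathbb F_q$, then the same combination of $E$-polynomials is zero.

Define a linear map on $R$ by
$$\varepsilon(q^{-j}[Y,h])=(uv)^{-j}\bigl(E(Y)-uv\,E(h^{-1}(c))\bigr),\qquad c\text{ general}.$$
To see that it is well defined, clear denominators and powers of $q$, and suppose that $\sum n_i[Y_i,h_i]=0$. By Fourier inversion, $\sum n_i\,\#h_i^{-1}(c)(\mathbb F_q)$ is independent of $c\in\mathbb F_q$. So $q$ times this number equals $\sum n_i\,\#Y_i(\mathbb F_q)$, and Katz's theorem applies.

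We have $\varepsilon([Y]\alpha)=E(Y)\varepsilon(\alpha)$, and elements of $\varepsilon(R_{\le k})$ have degree at most $2k$. So $\varepsilon$ extends continuously to $\hat R$, with values in series of decreasing total degree.

### Models

Let $K=\mathbb F_q((t))$ and $O=\mathbb F_q[[t]]$. Put $\Psi(\sum c_it^i)=\psi(c_0)$. Normalize $dx$ by $\operatorname{vol}(tO)=1$, and put $d^\times x=dx/|x|$. Let $\kappa(x)$ be the quadratic character of the leading coefficient of $x$.

We identify $K^\times/K^{\times2}$ with the set of pairs $(i,j)\in\mathbb F_2^2$, where $i=\operatorname{val}x \bmod 2$ and $\kappa(x)=(-1)^j$. For the torus $T$ with character lattice $M$, this gives $T(K)/T(K)^2=(N/2N)^2$, independently of $q$.

For $W\in\overline{\mathbb Q}[M]$, $m\in\frac12M$, a function $\vartheta:(N/2N)^2\to\mathbb Q$ and $\nu\in N$, put
$$\Phi_\vartheta(\nu)=g^{-2\langle m,\nu\rangle}\int_{\xi\in T(K),\ \operatorname{val}\xi=\nu}\vartheta(\xi)\,\Psi(W(\xi))\,d^\times\xi .$$
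The integral is a finite sum over jets, and quadratic characters are expressed by counting square roots. Hence $\Phi_\vartheta(\nu)\in R$.

Call a function on an $\mathbb F_2$-vector space *quadratic* if it has the form $2^k(-1)^Q\mathbf 1_L$. Here $k\in\mathbb Z$, $Q$ is a polynomial of degree at most $2$, and $L$ is an affine subspace, possibly empty.

Summing over one coordinate $i$ preserves this class. If $L$ is a graph in that direction, we substitute. Otherwise we write $Q=Q_0+iQ_1$ and use $\sum_i(-1)^{iQ_1}=2\cdot\mathbf 1_{Q_1=0}$.

**Definition.** A *model* consists of dual lattices $M,N$ of rank $D$ and the following data.

* **(M1)** A Laurent polynomial $W$ with support $A$, and $\ell\in N$ with $\langle a,\ell\rangle=1$ for all $a\in A$.
* **(M2)** A finite family $(b_x)_{x\in S}$ in $N$, nonnegative on $A$, generating a cone that contains $\ell$ in its interior in $N_{\mathbb R}$.
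* **(M3)** An element $m\in\frac12M$ with $\langle m,b_x\rangle=1$ for all $x$.
* **(M4)** A quadratic function $\theta$ on $(N/2N)^2$, invariant under every subgroup $b_x(K^\times)$.

We also require:

* **(M5)** For every $\vartheta$, we have $\Phi_\vartheta(\nu)\to0$ in $\hat R$ as $\nu\to\infty$.

Put
$$r=\langle m,\ell\rangle\in\tfrac12\mathbb Z,\qquad n=D-2r,\qquad J=g^{-2r}\sum_{\nu\in N}\Phi_\theta(\nu)\in\hat R .$$

**Lemma 2.** *Every reflexive Gorenstein cone $\sigma$ has a model with the same $n$ and with $\varepsilon(J)=E_{st}(\sigma)$.*

*Proof.* Let $A$ and $(b_x)$ be the primitive generators of $\sigma$ and $\sigma^\vee$. Take $\theta=1$ and general coefficients for $W$. By Bertini's theorem and homogeneity, the restriction $W_C$ of $W$ to a nonzero face $C$ has no critical point on $T$.

Suppose $\nu\notin\sigma^\vee$, and let $k=-\min_A\nu\ge1$. Under multiplication of $\xi$ by $T(1+t^kO)$, the function $\Psi(W(\xi))$ transforms by a character. This character is nontrivial because the leading form of $W$ has no critical point. So $\Phi_\vartheta(\nu)=0$.

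For $\nu\in\sigma^\vee$ we have $\Phi_\vartheta(\nu)\in R_{\le D-\langle m,\nu\rangle}$. This proves (M5).

Let $C$ be a face of dimension $c$, and let $T_C$ be the torus with character lattice $M\cap\operatorname{span}C$. For $\nu$ in the relative interior of $C^*$,
$$\Phi_1(\nu)=q^{-\langle m,\nu\rangle}(q-1)^{D-c}[T_C,W_C].$$
By Ehrhart reciprocity, these terms sum to $h^*(C^*;q)[T_C,W_C]$.

For $c>0$ we have $[T_C,W_C]=q[Z_C]-(q-1)^{c-1}$, where $Z_C$ is the hypersurface $W_C=0$ in $T_C/\ell(\mathbb G_m)$. The formula for $E(Z_C)$ from [BB2], in the form given in the proof of [BM, Prop. 5.5], says that
$$\varepsilon[T_C,W_C]=(-1)^c\sum_{C'\le C}u^{\dim C'}\tilde S(C';v/u)\,G([C^*,C'^*];uv).$$
This also holds for $c=0$. Multiply by $h^*(C^*;uv)$ and sum over $C$. For fixed $C'$, the sum over $C$ contributes the factor $(-1)^{\dim C'}\tilde S(C'^*;uv)$, by the definition of $\tilde S$. The total is $(uv)^rE_{st}(\sigma)$. ∎

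In any model, we regard $W$ as a polynomial in the variables $S$, with exponents $a_x=\langle a,b_x\rangle$. Write $\ell=\sum\mu_xb_x$ with all $\mu_x>0$. Then $\sum\mu_xa_x=1$ for all $a\in A$. In particular, no monomial of $W$ divides another.

**Lemma 3.** *In a model, $A$ spans $M_{\mathbb R}$. Moreover, there are masses $\lambda_a>0$, for $a\in A$, with total mass $r$ and load $1$ on each variable.*

*Proof.* It suffices to show that $m$ is interior to the cone generated by $A$. If not, some $\nu\ne0$ in $N$ is nonnegative on $A$ and satisfies $\langle m,\nu\rangle\le0$. For $j\ge0$ we then have
$$\Phi_1(2\ell+2j\nu)=q^{-2r-2j\langle m,\nu\rangle}(q-1)^D.$$
Applying $\varepsilon$ shows that this contradicts (M5). ∎

## 5. Reduction of models

Call a model *minimal* if no $b_x$ can be omitted without violating (M2). In a minimal model the $b_x$ are distinct.

A *cube* consists of three disjoint pairs of variables with two properties:

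* Every monomial of $W$ involving any of the six variables is exactly a product of one variable from each pair.
* These monomials, viewed as vertices of $[0,1]^3$, affinely span $\mathbb R^3$.

A model is *reduced* if it is minimal, has no cube, and all its monomials have degree at least $3$.

**Proposition 4.** *For every model, either $J=0$, or $J=2^kJ'$ for some $k$ and a reduced model with the same $n$ and with value $J'$.*

*Proof.* We use induction on $|S|$. Omitting a redundant $b_x$ changes neither $n$ nor $J$, so assume the model is minimal.

We will divide $T$ by the subtorus generated by certain $b_x$. The element $\ell$ and the remaining $b_x$ are replaced by their images. This preserves the interiority condition in (M2). In Cases 2–4 we obtain identities
$$\sum_{\nu\mapsto\nu'}\Phi_\vartheta(\nu)=g^{D-D'}\,\Phi'_{\vartheta'}(\nu'),\qquad 2(r-r')=D-D',\tag{1}$$
in which every function $\vartheta'$ arises from some $\vartheta$. These imply (M5) for the new model, as well as $n'=n$ and $J'=J$.

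We evaluate such sums as follows. Suppose $b_x$ is the cocharacter of a split factor $\mathbb G_m$ with coordinate $x$, and $\vartheta$ is invariant under it. Since $\langle m,b_x\rangle=1$, the measure in that direction is $dx$. With $\nu'$ fixed, summing over $\operatorname{val}x\ge-j$ amounts to integrating over $t^{-j}O$. This is valid in $\hat R$: the integrand is invariant under some $t^kO$, with $k$ independent of $q$, and
$$\sum_{i\ge k}(q-1)q^{-i}=q^{1-k}=\operatorname{vol}(t^kO).$$
The same applies to several coordinates at once.

**Case 1: $W$ has a linear monomial.** Its variable occurs nowhere else. So $T=\mathbb G_m\times T'$ and $W=cx+W'$. Since $\int_{t^{-j}O}\Psi(cx)\,dx=0$ for $j\ge0$, we get $J=0$.

**Case 2: some $a\in A$ is the square of a variable whose vector $b$ is primitive.** Split off $b(\mathbb G_m)$, with coordinate $x$. Then
$$W=zx^2+Bx+C,$$
where $B,C$ are functions on $T'$ and $z$ is a constant times a character. Put
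$$W'=C-B^2/(4z),\qquad m'=m-a/2.$$
The new exponents have the form $a_1+a_2-a$ with $a_1,a_2\in A$. Since $a$ vanishes on all the other $b_y$, conditions (M1)–(M3) hold.

Over all sufficiently large balls,
$$\int\Psi(zx^2)\,dx=(\kappa(z)g)^{\operatorname{val}z+1}.$$
Indeed, scaling reduces to $\operatorname{val}z\in\{0,1\}$. Then only $x\in O$ contributes, giving $\kappa(z)g$ or $q$, respectively.

Completing the square gives (1) for $\vartheta$ pulled back from $T'$, with
$$\vartheta'=\vartheta\cdot\kappa(z)^{\operatorname{val}z+1}.$$
The extra factor is a quadratic function with values $\pm1$. The exponent of $z$ is congruent to $a$ modulo $2M$, so it pairs evenly with every $b_y$. This gives (M4).

**Case 3: some $a\in A$ is the square of a variable whose vector $b$ is not primitive.** Then $b=2b_0$ with $\langle a,b_0\rangle=1$. By parity the variable occurs nowhere else. So $T=\mathbb G_m\times T'$, with first coordinate $z=\xi^a$, and $W=cz+W'$. Put $m'=m-a/2$.

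Write $\vartheta_{ij}$ for the function on $T'(K)$ obtained by giving $z$ the square class $(i,j)$. The contributions are:

* zero from $\operatorname{val}z<0$;
* $\frac12\bigl((g-1)\vartheta_{00}-(g+1)\vartheta_{01}\bigr)$ from $\operatorname{val}z=0$;
* $\frac12(\vartheta_{00}+\vartheta_{01})$ from the positive even valuations;
* $\frac g2(\vartheta_{10}+\vartheta_{11})$ from the positive odd valuations.

Thus (1) holds with
$$\vartheta'=\tfrac12\sum_{i,j}(-1)^{j(i+1)}\vartheta_{ij}.$$
This operation fixes functions pulled back from $T'$ and preserves quadratic functions. The other $b_y$ act trivially on $z$, so (M4) holds.

**Case 4: $W$ has no linear or square monomial, but has a monomial $a=xy$.** We have $\mu_x+\mu_y=1$; say $\mu_y\ge\frac12$. Then $W$ is at most linear in $y$.

Some other monomial contains $y$. Otherwise Lemma 3 would give $\lambda_a=1$, so $x$ too would occur only in $a$, and then $b_x=b_y$. Thus $(b_x,b_y)$ takes both values $(1,1)$ and $(0,1)$ on $M$.

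We may therefore split $T=\mathbb G_m^2\times T'$, with coordinates $x,y$ such that $xy=\xi^a$. Then
$$W=y(cx+B)+C(x),$$
where $B$ and the coefficients of the polynomial $C$ are functions on $T'$. Put
$$W'=C(-B/c),\qquad m'=m-a.$$
The new exponents have the form $a_0+\sum_{i}(a_i-a)$ with $a_0,a_i\in A$. So (M1)–(M3) hold.

Integrating over $y\in t^{-j}O$ gives $q^{j+1}$ times the indicator function of $cx+B\in t^{j+1}O$. This is a ball of volume $q^{-j}$ in $x$. So the double integral over large balls is $q\,\Psi(W')$. This proves (1), with $\vartheta$ the pullback of $\vartheta'$.

**Case 5: there is a cube.** Let $A_0\subset\{0,1\}^3$ be its set of monomials. Four affinely independent vertices of the cube form either a unimodular simplex or a regular tetrahedron. So either $A_0$ affinely generates $\mathbb Z^3$, or $A_0$ is a regular tetrahedron $\{a_1,\dots,a_4\}$.

*The tetrahedron.* The six vectors are the $b_{ij}$ that take the value $1$ on $a_i,a_j$ and $0$ on the rest of $A$. Replace them by the four vectors $b_i=b_{ij}+b_{ik}-b_{jk}$. These satisfy
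$$\langle a_j,b_i\rangle=2\delta_{ij},\qquad \langle m,b_i\rangle=1,\qquad 2b_{ij}=b_i+b_j.$$
All the axioms persist, $n$ and $J$ are unchanged, and $|S|$ decreases.

*The generating case.* Here $M=\mathbb ZA_0\oplus M'$, where $M'$ is the annihilator of the six vectors. The data split as a product, and $\theta$ is pulled back from $T'$. The first factor has rank $4$ and index $2$. In suitable coordinates its measure is $dp\,dp'dx\,dy$ and its potential is
$$pF_1(x,y)+p'F_2(x,y),$$
with each $F_i$ of degree at most one in each variable. Both factors satisfy (M5), because $\Phi_1(2\ell)$ is a unit of $\hat R$ for each of them.

We compute the value $J_0$ of the first factor. Let $Y$ be the scheme $F_1=F_2=0$ in $\mathbb G_m^2$. Integrating over $p,p'\in t^{-j}O$ gives $q^{2j+2}$ times the indicator function of $F_1,F_2\in t^{j+1}O$. Integrating next over $\operatorname{val}(x,y)=(0,0)$ gives $q^2[Y_j]$, where $Y_j$ is the $j$-th jet scheme of $Y$. By (M5), this sequence converges.

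A nonzero tangent vector of $Y$ would give $\dim Y_j\ge j/2$, by multiplying it by series of order greater than $j/2$. Applying $\varepsilon$ shows that this is impossible. So $Y$ consists of $k$ reduced points, and $k\le2$ by Bézout's theorem on $\mathbb P^1\times\mathbb P^1$.

The ideal of $Y$ therefore contains a polynomial in $x$ and a polynomial in $y$, both with nonzero constant term. It follows that each fixed $\operatorname{val}(x,y)\ne(0,0)$ contributes zero for large $j$. Thus $J_0=k$, and $J=kJ'$ with $k\in\{0,1,2\}$.

If none of the five cases applies, the model is reduced. ∎

**Proposition 5.** *A reduced model satisfies $r\le12n$ and $D\le25n$.*

*Proof.* Assume $D>0$, so that $r=\sum\mu_x>0$. Use the masses of Lemma 3, and put
$$e=|S|-3r=\sum\lambda_a(\deg a-3)\ge0.$$
Since $r\ge\frac12$, we have $|S|\ge2$.

*Weights.* Embed $M_{\mathbb R}$ in $\mathbb R^S$. Let $w_x$ be the image of the $x$-th unit vector in $\mathbb R^S/(M_{\mathbb R}\cap\ell^\perp)$. All monomials of $W$ have the same weight.

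Linear forms on this quotient are vectors $c$ with $\sum c_xb_x\in\mathbb R\ell$. If $c\ge0$ is nonzero, pairing with $m$ shows that $\sum c_xb_x$ is a positive multiple of $\ell$. The form $\mu$ is strictly positive. If an extremal ray of the weight cone carried only $x$, a supporting form would express $\ell$ as a strictly positive combination of the other vectors. These would still span $N_{\mathbb R}$, since $\mu_x>0$. This contradicts minimality, so $S$ is doubled.

*Decomposition of $W$.* Choose a facet of the weight cone, with supporting form $c\ge0$ normalized by $\sum c_xb_x=\ell$. Then $\sum c_xa_x=1$ for all $a\in A$. Every variable occurs in $W$, so $c_x\le1$. Put
$$Z=\{x:c_x=0\},\qquad P_1=\{x:c_x=1\},\qquad P_2=\{x:0<c_x<1\}.$$
The set $Z$ is doubled, with $\rho=|S|-D$. Put $s=|Z|-2\rho$. We have
$$W=\sum_{p\in P_1}pF_p+W_2,$$
where the $F_p$ involve only $Z$, and every monomial of $W_2$ has degree at least $2$ in $P_2$.

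Each $pF_p$ has mass $1$. So $W_2$ has mass $r_2=r-|P_1|$, and $\tau:=|P_2|-r_2\ge r_2$. Substituting the definitions gives
$$2n=e+s+\tau.\tag{2}$$

Call a monomial of $W$ *good* if it is $pxx'$ with $p\in P_1$ and $xx'$ good for $Z$. By Lemma 1, the other monomials have mass
$$\beta\le\tau+e+3s.\tag{3}$$

*Claim: the good monomials have total load at most $1$ on each doublet $\{x,y\}$ of $Z$.*

Suppose not. Then both $x$ and $y$ occur in good monomials. Say $w_x=\alpha w_y$ with $\alpha\ge1$, and let $pyx'$ be good.

If $\alpha>1$, then $y$ divides $F_p$. When $x'$ lies in another doublet, this holds because $y$ is the only monomial in $x,y$ of weight $w_y$. When $x'\in\{x,y\}$, it holds because a power $x^k$ with $k\ge2$ has too large a weight. Now $pF_p$ has mass $1$ and the total load on $y$ is $1$. So $a_y=a_p$ for all $a\in A$, giving $b_y=b_p$, a contradiction. Hence $w_x=w_y$.

Consider those $p$ for which $pF_p$ has a good monomial involving $x$ or $y$. Each such $F_p$ is homogeneous in $x,y$, of degree $d_p\in\{1,2\}$. Comparing loads gives $1<\sum d_p\le2$. So $\sum d_p=2$, and $x,y$ occur nowhere else. This yields the relation
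$$b_x+b_y-\sum d_pb_p=0.$$
As a linear form on weights, this relation takes a negative value. It is therefore negative on an extremal ray, and so on two variables with proportional weights. Thus there are exactly two such variables $p,p'$, with $d_p=d_{p'}=1$. Their weights are equal because $c_p=c_{p'}=1$.

It follows that $F_p$ and $F_{p'}$ have the same weight. They involve only $\{x,y\}$ and one further doublet $\{x',y'\}$. Each of their monomials involves $x'$ or $y'$, and their total mass is $2$. So each has degree exactly one in $x',y'$. Both $x'$ and $y'$ occur here, and they occur nowhere else. In particular $w_{x'}=w_{y'}$.

The three pairs $\{x,y\}$, $\{x',y'\}$, $\{p,p'\}$ thus have the first property of a cube. Within each pair, the difference of the unit vectors lies in $M_{\mathbb R}=\operatorname{span}A$. By disjointness of supports, it lies in the span of the monomials involving these six variables. This gives the second property. A reduced model has no cube, so the claim follows.

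*Conclusion.* Let $\delta$ be the number of doublets of $Z$. By the claim, $2(r-\beta)\le\delta$. Also by the claim, the non-good monomials have load at least $1$ on each doublet. Every monomial involves a variable outside $Z$, so
$$\delta\le\sum_{a\text{ not good}}\lambda_a(\deg a-1)\le2\beta+e.$$
Using (2) and (3),
$$r\le2\beta+\tfrac12e\le2\tau+\tfrac52e+6s\le12n.$$
Finally, $D=n+2r\le25n$. ∎

## 6. Proof of Theorem A

**Lemma 6.** *For fixed $n$, reduced models give finitely many tuples $(M,A,m,\ell)$ up to isomorphism.*

*Proof.* Both $D$ and $2r\in\mathbb Z_{\ge0}$ are bounded. Assume $D>0$ and put $M_0=M\cap\ell^\perp$. By Lemma 3,
$$\Delta=2r\operatorname{conv}(A)-2m$$
is a full-dimensional lattice polytope for $M_0$, with $0$ in its interior.

Each $b_x$ is at least $-2$ on $\Delta$. If $a\in M_0$ and $2a$ is interior to $\Delta$, then $\langle a,b_x\rangle\ge0$ for all $x$. Since $\sum\mu_x\langle a,b_x\rangle=0$, this forces $a=0$.

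By (LZ) with $l=2$, there are finitely many possibilities for $\Delta$ together with its lattice points $0$ and $\delta_a=2ra-2m$, for $a\in A$. Fix $a_0\in A$. The formulas
$$M=M_0\oplus\mathbb Za_0,\qquad a=a_0+\frac{\delta_a-\delta_{a_0}}{2r},\qquad m=ra_0-\frac{\delta_{a_0}}2$$
recover the tuple. ∎

The reductions need not keep the coefficients of $W$ general. We therefore need a statement that is uniform in the coefficients.

**Lemma 7.** *Fix $(M,A,m,\ell,\theta)$. Among all models with these data, $\varepsilon(J)$ takes finitely many values.*

*Proof.* Assume $D>0$. We show that only finitely many functions $\nu\mapsto\varepsilon(g^{-2r}\Phi_\theta(\nu))$ occur as $W$ ranges over all polynomials with support $A$. By linearity, it suffices to treat $\theta(\xi)=\kappa(\xi^a)$ with $a\in M$.

Average the integrand over $\xi\mapsto\ell(z)\xi$, for $z\in O^\times$. This replaces $(q-1)\Psi(W)$ by the following function.

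* If $\langle a,\ell\rangle$ is even, it is $q-1$, $-1$ or $0$, according as $\operatorname{val}W$ is positive, zero or negative.
* If $\langle a,\ell\rangle$ is odd, it is $g\,\kappa(W)$ when $\operatorname{val}W=0$, and $0$ otherwise.

So $(q-1)\Phi_\theta(\nu)$ is the sum of a term independent of $W$ and a finite combination, with coefficients independent of $W$, of the integrals
$$\int_{\operatorname{val}\xi=\nu,\ \operatorname{val}W=j}\kappa(h)\,d^\times\xi,\qquad h\in\{\xi^a,\xi^aW\},\quad \min_A\nu\le j\le0 .$$

We evaluate these by Denef's method [De]. Choose a smooth projective compactification of $T\setminus\{W=0\}$ with simple normal crossing boundary $\bigcup Y_i$. Let $Y_I^\circ$ be its open strata. In local coordinates, $W$, $\omega_T$ and all characters are monomials times units. Integrating on each residue disc gives
$$\sum_{I,k}\bigl([\tilde Y_I^\circ]-[Y_I^\circ]\bigr)\,(q-1)^{|I|}\,q^{-\sum_{i\in I}k_i(1+\operatorname{ord}_{Y_i}\omega_T)}.$$
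The notation is as follows.

* $I$ runs over the index sets such that $Y_I^\circ\ne\emptyset$ and $h$ has even order along each $Y_i$ with $i\in I$.
* $\tilde Y_I^\circ$ is the étale double cover of $Y_I^\circ$ defined by $\sqrt h$.
* $k\in\mathbb Z_{>0}^I$ runs over the vectors for which $\sum k_i\operatorname{ord}_{Y_i}$ equals $\nu$ on characters and $j$ on $W$.

The sum is finite, because $T\setminus\{W=0\}$ is closed in $T\times\mathbb G_m$ and so the domain of integration is compact.

Thus our function of $\nu$ is determined by the multiplicities along the $Y_i$ and the $E$-polynomials of the strata and their double covers. By resolution of the generic fibre and Noetherian induction, the compactifications can be chosen in finitely many families with constant multiplicities. In each family the $E$-polynomials take finitely many values, by constructibility. ∎

*Proof of Theorem A.* By Lemma 2 and Proposition 4, either $E_{st}(\sigma)=0$, or $E_{st}(\sigma)=2^k\varepsilon(J)$ for a reduced model with the same $n$. Absorbing a power of $2$, we may assume that its function $\theta$ takes values in $\{0,\pm1\}$.

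Lemma 6 then leaves finitely many possibilities for $(M,A,m,\ell,\theta)$, and Lemma 7 leaves finitely many for $\varepsilon(J)$. So the polynomials $E_{st}(\sigma)$ fall into finitely many classes under multiplication by powers of $2$. Choose one cone $\sigma_j$ for each class. The assertion for the dual cones follows from the mirror formula in Section 1.

If $n=0$, Proposition 5 gives $D=0$ for the reduced model. Its value $J$ is then the constant $\theta$, which is $0$ or $\pm2^k$. Since $E_{st}(\sigma)$ is a nonnegative integer in this case [NS], it is zero or a power of $2$. ∎
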